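# Non-uniqueness for the three-dimensional Cahn–Hilliard equation and tumor growth system with non-degenerate mobility

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finite-energy solutions of the Cahn–Hilliard equation with a smooth positive mobility are unique in two dimensions. We prove that this is false in three dimensions, both for the Cahn–Hilliard equation and for the associated tumor growth system. For regular potentials, uniqueness fails for every non-constant mobility that approaches a positive limit at a mild rate. For the logarithmic potential it fails for mobilities uniformly as close to a constant as we wish. The data with more than one solution are dense in the energy space. The solutions satisfy the energy identity, are strong for positive times, and stay away from the singularities of the potential.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded smooth domain. We consider

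$$
\partial_t\varphi=\operatorname{div}(m(\varphi)\nabla\mu)+p(\varphi)(\sigma-\mu),\qquad
\mu=-\Delta\varphi+F'(\varphi),\qquad
\partial_t\sigma=\Delta\sigma-p(\varphi)(\sigma-\mu),
\tag{1.1}
$$

with $\partial_\nu\varphi=\partial_\nu\mu=\partial_\nu\sigma=0$ and initial data $(\varphi_0,\sigma_0)$. This is the tumor growth model of Hawkins-Daarud, van der Zee and Oden [HZO], without chemotaxis and with constant nutrient mobility. For $p=0$, the first two equations are the Cahn–Hilliard equation with concentration-dependent mobility. The energy identity is

$$
\frac{d}{dt}\int_\Omega\Big(\tfrac12|\nabla\varphi|^2+F(\varphi)+\tfrac12\sigma^2\Big)
+\int_\Omega\Big(m(\varphi)|\nabla\mu|^2+|\nabla\sigma|^2+p(\varphi)(\sigma-\mu)^2\Big)=0 .
\tag{1.2}
$$

### Previous results

For constant $m$, Frigeri, Grasselli and Rocca [FGR] proved uniqueness of finite-energy solutions of (1.1). Colli, Gilardi, Rocca and Sprekels [CGRS] proved an error estimate for a viscous approximation. It holds for every solution of the limit problem, and so also gives uniqueness. For a related tumor model, Garcke and Lam [GL] proved existence for variable mobilities and uniqueness for constant ones.

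For variable $m$, uniqueness has been a long-standing question even when $p=0$.

- Global weak solutions were constructed by Elliott and Garcke [EG] and by Barrett and Blowey [BB]. In three dimensions, [BB] gives local strong solutions, and uniqueness under the extra condition
$$
\partial_t\varphi\in L^{8/5}(0,T;L^2),\qquad \varphi\in L^{8}(0,T;H^2),\qquad \mu\in L^{8/3}(0,T;H^1).
\tag{1.3}
$$
- Schimperna [S] constructed attractors in a framework that does not require uniqueness.
- Conti, Galimberti, Gatti and Giorgini [CGGG] proved uniqueness of weak solutions in two dimensions for every positive $C^2$ mobility.
- In three dimensions, Conti, Gatti, Giorgini and Schimperna [CGGS] obtained local strong well-posedness, and global strong solutions near energy minimizers.

See [CGR, §1.1] for a recent account. To our knowledge, uniqueness of weak solutions in three dimensions has remained open. We answer this question in the negative.

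### New results

Throughout, $I\subset\mathbb R$ is an open interval, $m,F\in C^\infty(I)$, $m>0$, and $p\ge0$ is locally Lipschitz on $I$. The choice $p=0$ is allowed.

A *regular energy solution* on $[0,T]$ is a weak solution of (1.1) such that:

- $\varphi$ takes values in a compact subset of $I$;
- $\varphi\in C([0,T];H^1)\cap L^2(0,T;H^3)$, $\ \mu,\sigma\in L^2(0,T;H^1)$, and $\partial_t\varphi,\partial_t\sigma\in L^2(0,T;(H^1)')$;
- $\varphi\in L^2(\tau,T;H^4)\cap H^1(\tau,T;L^2)$ for every $\tau>0$;
- the integrated form of (1.2) holds on every subinterval of $[0,T]$.

We say that *uniqueness fails densely* if there is a set of data $\varphi_0$, dense in $\{\varphi\in H^1(\Omega):\varphi\in\bar I\text{ a.e.}\}$, with the following property. For each such $\varphi_0$ and each $\sigma_0\in L^2(\Omega)$, there are $T>0$ and two regular energy solutions with these data such that
$$\lim_{t\downarrow0}\|\varphi_1(t)-\varphi_2(t)\|_{L^\infty}>0 .$$

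**Theorem 1 (regular potentials).** *Let $I=\mathbb R$ and assume*

$$
m\text{ is not constant},\qquad \int_0^\infty s\,|m'(s)|\,ds<\infty,\qquad m(+\infty)>0 .
\tag{M}
$$

*Then uniqueness fails densely, for every $F$ and $p$.*

Condition (M) holds for $2+\tanh s$, for $1+(1+s^2)^{-1}$, and for every non-constant positive smooth mobility that is constant for large $s$. For the quartic potential and bounded Lipschitz $p$, combining Theorem 1 with [CGRS, FGR] gives a dichotomy: among mobilities satisfying the last two conditions in (M), **uniqueness holds if and only if $m$ is constant**. In particular, the error estimate of [CGRS] has no analogue valid for all limit solutions under (M).

**Theorem 2 (singular potentials).** *Let $I=(-1,1)$ and let $F,p$ be arbitrary; for instance, $F$ may be the logarithmic potential. Uniqueness fails densely in each of the following cases.*

*(a) The mobility is $m(\cdot/\delta)$, where $m$ satisfies (M) and $0<\delta<\delta_0(m)$.*

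*(b) The mobility is a suitable smooth perturbation of any given positive $m_0\in C^\infty(I)$. The perturbation can be taken arbitrarily small in $L^\infty$ and supported in any prescribed open subinterval.*

The data in both theorems are bounded, smooth except at one interior point, and in $W^{1,q}$ for all $q<3$. Both solutions satisfy (1.3) with the three Lebesgue spaces in time replaced by the corresponding weak Lebesgue spaces. Thus the criterion of Barrett and Blowey is sharp. For $p=0$, the logarithmic potential and a non-degenerate mobility, the two solutions continue as global weak solutions by [BB].

We make no claim about singularity formation from smooth data, or about the unperturbed mobility $1-s^2$.

### Method

We construct two self-similar solutions $\Phi(x/t^{1/4})$ of the leading part of the equation, with the same datum homogeneous of degree zero. Such data have locally finite energy in three dimensions, but not in two unless they are constant.

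Using self-similar solutions to prove non-uniqueness follows work on the harmonic map flow [GR, GGM] and on the Navier–Stokes equations [JS]. The passage to a bounded domain is in the spirit of [ABC].

The new step is the construction of the two profiles. We start from a solution of the linear equation whose minimum is attained on a circle and is very flat. At large amplitude, the mobility differs appreciably from its limit only in a thin tube around this circle. The tube acts as a ring of dipoles, as in the theory of small inclusions [CV], and the field of these dipoles changes the depth of the minimum. We show that this feedback can be arbitrarily strong and of either sign.

## 2. The self-similar equation

We write $\|\cdot\|$ for the $L^2$ norm and $\langle y\rangle=(1+|y|^2)^{1/2}$. Set
$$\mathcal H^j=\{f:\langle y\rangle f\in H^j(\mathbb R^3)\},\qquad \mathcal H^\infty=\bigcap_j\mathcal H^j,\qquad \mathcal L=\Delta^2-\tfrac14\,y\cdot\nabla .$$
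Let $k$ be the kernel of $e^{-\Delta^2}$ on $\mathbb R^3$. It is a radial Schwartz function with integral one.

A *homogeneous datum* is a function $g\in C^\infty(\mathbb R^3\setminus\{0\})$ that is homogeneous of degree zero. Put $H_g=k*g$. Then $(e^{-t\Delta^2}g)(x)=H_g(x/t^{1/4})$ is smooth up to $t=0$ away from $x=0$. Hence

$$
\mathcal LH_g=0,\qquad |\nabla^jH_g|\le C_j\langle y\rangle^{-j},\qquad \nabla\Delta H_g\in\mathcal H^\infty .
\tag{2.1}
$$

An *expander with datum $g$* is a solution of

$$
\operatorname{div}(m(\Phi)\nabla\Delta\Phi)=\tfrac14\,y\cdot\nabla\Phi,\qquad \Phi-H_g\in\mathcal H^\infty .
\tag{2.2}
$$

Theorems 1 and 2 follow from the next two results.

**Theorem 3.** *Under (M), there are two distinct expanders with the same datum.*

**Proposition 4.** *If there are two distinct expanders with the same datum and with values in a compact subset of $I$, then uniqueness fails densely.*

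We first invert $\mathcal L$. For a Schwartz vector field $J$, define
$$\widehat{\mathcal GJ}(\zeta)=-\int_0^1e^{-(1-s)|\zeta|^4}\,i\zeta\cdot\hat J(s^{1/4}\zeta)\,ds,\qquad \mathcal TJ=\nabla\Delta\mathcal GJ .$$
Splitting the integral at $s=1/2$ shows that $\mathcal GJ$ is Schwartz. This is Duhamel's formula at time one for the source $-\operatorname{div}[t^{-3/4}J(x/t^{1/4})]$. By scaling, $\mathcal L\mathcal GJ=-\operatorname{div}J$. In physical variables,

$$
\mathcal GJ(y)=\int\Gamma(y,z)\cdot J(z)\,dz,\qquad
\Gamma(y,z)=-\int_0^1\nabla k\Big(\frac{y-(1-\tau)^{1/4}z}{\tau^{1/4}}\Big)\frac{d\tau}{\tau}.
\tag{2.3}
$$

Let $O_\alpha$ be the rotation by the angle $\alpha$ about the $y_3$-axis, and set
$$\bar\Gamma(y,z)=\frac1{2\pi}\int_{-\pi}^{\pi}\Gamma(O_\alpha y,z)\,d\alpha .$$
Then $\bar\Gamma(O_\alpha y,z)=\bar\Gamma(y,z)$ and $\bar\Gamma(y,O_\alpha z)=O_\alpha\bar\Gamma(y,z)$. For axisymmetric $J$, we may replace $\Gamma$ by $\bar\Gamma$ in the formula for $\mathcal GJ$.

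**Lemma 5.**

*(a) $\mathcal G$ extends to a bounded map $L^2\to H^3$, and $\|\mathcal TJ\|\le\|J\|$.*

*(b) $\mathcal G$ maps $\mathcal H^j$ into $\mathcal H^{j+3}$. If $q\in W^{j,\infty}$ and $|q|\le\frac12$, then $1-q\mathcal T$ is invertible on $\mathcal H^j$.*

*(c) $|\bar\Gamma(y,z)|\le C\langle z\rangle$, and $\bar\Gamma$ is continuous at every $(y,z)$ with $z$ off the axis.*

*Proof.* Suppose $v$ is Schwartz and $(\mathcal L+\lambda)v=-\operatorname{div}J+f$ with $\lambda\ge0$. Testing with $-\Delta v$ and with $v$ gives
$$\|\nabla\Delta v\|^2+(\tfrac18+\lambda)\|\nabla v\|^2=-(J,\nabla\Delta v)-(f,\Delta v),$$
$$\|\Delta v\|^2+(\tfrac38+\lambda)\|v\|^2=(J,\nabla v)+(f,v).$$
Therefore

$$
\|\nabla\Delta v\|\le\|J\|+C\|f\|,\qquad \|v\|_{H^3}\le C(\|J\|+\|f\|).
\tag{2.4}
$$

This proves (a).

For (b), let $\psi=\mathcal GJ$. For any multi-index $\beta$,
$$\mathcal L\partial^\beta\psi=-\operatorname{div}\partial^\beta J+\tfrac{|\beta|}4\partial^\beta\psi,$$
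$$(\mathcal L+\tfrac14)(y_i\partial^\beta\psi)=-\operatorname{div}(y_i\partial^\beta J)+\partial^\beta J_i+4\partial_i\Delta\partial^\beta\psi+\tfrac{|\beta|}4y_i\partial^\beta\psi .$$
List as $Z_1,Z_2,\dots$ first the operators $\partial^\beta$ and then the operators $y_i\partial^\beta$, each group in order of increasing $|\beta|\le j$. Induction with (2.4) gives
$$\|Z_n\psi\|_{H^3}\le C\sum_{l\le n}\|Z_lJ\|,\qquad \|Z_n\mathcal TJ\|\le\|Z_nJ\|+C\sum_{l<n}\|Z_lJ\| .$$
The first bound is the mapping property. The second bound and Leibniz's rule give
$$\|Z_n(q\mathcal TJ)\|\le\tfrac12\|Z_nJ\|+C\sum_{l<n}\|Z_lJ\|.$$
For small $\epsilon$, the operator $q\mathcal T$ is thus a strict contraction in the equivalent norm $\sum_n\epsilon^n\|Z_nJ\|$ on $\mathcal H^j$.

For (c), the argument of $\nabla k$ in (2.3) differs from $(y-z)\tau^{-1/4}$ by at most $\tau^{3/4}|z|$. Hence
$$|\Gamma(y,z)|\le\int_0^\infty|\nabla k((y-z)\tau^{-1/4})|\,\frac{d\tau}\tau+C|z| .$$
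The integral is finite because $\nabla k(0)=0$, and its value does not depend on $y-z\ne0$. Also, $\Gamma$ is continuous off the diagonal. If $z$ is off the axis, then $O_\alpha y\neq z$ for almost every $\alpha$, so dominated convergence applies. ∎

## 3. Linear solutions with a flat circle of minima

Call an axisymmetric $H=H_g\ge0$ a *ring profile* if:

- $H$ vanishes on a circle $\mathcal C$ of positive radius about the axis;
- $H$ has positive infimum outside every neighborhood of $\mathcal C$;
- the minimum is non-degenerate in a meridian half-plane.

By the Morse lemma, there is a continuous density $h\mapsto A_h>0$ such that, for small $\delta$,

$$
\int_{\{H\le\delta\}}f(H)\,dy=\int_0^\delta f(h)A_h\,dh .
\tag{3.1}
$$

Fix $y_0\in\mathcal C$ and set
$$A=A_0,\qquad b=\nabla\Delta H(y_0),\qquad w=\bar\Gamma(y_0,y_0).$$
The number $A\,b\cdot w$ will measure the feedback.

**Proposition 6.** *There is $\varepsilon_0\in(0,1]$ such that, for each choice of sign, there are ring profiles with $\pm\, b\cdot w\ge\varepsilon_0|b||w|$ and with $A|b\cdot w|$ arbitrarily large.*

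We use data concentrated near a cone, for which $H_g$ is approximated by a one-dimensional flow.

Let $\theta$ be the angle from the positive $y_3$-axis. For small $\eta>0$, use the meridian coordinates
$$\xi=\frac{\theta-\sqrt\eta}{\eta},\qquad s=(\eta|y|)^{-4}.$$
Let $y_\eta$ be a point with $(\xi,s)=(0,1)$, and let $e_r,e_\theta$ be the spherical unit vectors there.

For bounded $G:\mathbb R\to\mathbb R$, put $U_G(\cdot,s)=e^{-s\partial_\xi^4}G$. For $G\in\mathbb R+C_c^\infty(\mathbb R)$ and small $\eta$, the function $g^\eta=G(\xi)$ is a homogeneous datum. Let $U_G^\eta(\xi,s)$ be $H_{g^\eta}$ written in these coordinates, and let $b_G^\eta=\nabla\Delta H_{g^\eta}(y_\eta)$.

**Lemma 7.** *As $\eta\to0$, we have $U^\eta_G-U_G\to0$ uniformly on the domain of $U_G^\eta$, and in $C^\infty_{\rm loc}(\mathbb R\times(0,\infty))$. Moreover,*
$$b^\eta_G\cdot e_\theta\to\partial_\xi^3U_G(0,1),\qquad |b_G^\eta\cdot e_r|\le C\eta\|G\|_\infty ,$$
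*where $C$ is an absolute constant.*

*Proof.* Applying $\Delta$ to $\mathcal LH_g=0$ gives $y\cdot\nabla\Delta H_g=4\Delta^3H_g-2\Delta H_g$. The right side is bounded by $C\|g\|_\infty$, which proves the last estimate.

For the other claims we may assume $G\in C_c^\infty$. Let $u=e^{-t\Delta^2}g^\eta$, $\omega=y/|y|$ and $\lambda=s^{1/4}$. Then

$$
U^\eta_G(\xi,s)=u(\omega,\eta^4s)=\int k(z)\,g^\eta(\omega+\eta\lambda z)\,dz .
\tag{3.2}
$$

Put $\omega_\eta=\eta y_\eta$. Since $\nabla^2\theta=O(\eta^{-1/2})$ within distance $O(\eta)$ of $\omega_\eta$, for bounded $X$ we have
$$\theta(\omega_\eta+\eta X)=\sqrt\eta+\eta X\cdot e_\theta+O(\eta^{3/2}).$$
Thus $g^\eta(\omega_\eta+\eta X)-G(X\cdot e_\theta)\to0$ boundedly and locally uniformly. By convolution,
$$u(\omega_\eta+\eta X,\eta^4s)-U_G(X\cdot e_\theta,s)\to0$$
uniformly for bounded $(X,s)$, and with all derivatives locally in $s>0$. At $s=1$, the first term is $H_{g^\eta}(y_\eta+X)$. Also, in the meridian of $y_\eta$, we have $(\omega-\omega_\eta)/\eta-\xi e_\theta\to0$ in $C^\infty_{\rm loc}$ as a function of $\xi$. This proves the local statements.

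It remains to show that $U_G^\eta$ is uniformly small when $|\xi|+s$ is large and $\eta$ is small; the same is clear for $U_G$.

If $\lambda$ is bounded and $|\xi|$ is large, the integrand in (3.2) vanishes unless $\lambda|z|\ge c|\xi|$. So the integral is small.

For large $\lambda$, note that each cone $\{\theta=\text{const}\}$ has area at most $C\varrho^2$ in $B_\varrho(\omega)$, and that $|\nabla\theta|\ge(1+\varrho)^{-1}$ in this ball. The coarea formula gives
$$|B_\varrho(\omega)\cap\operatorname{supp}g^\eta|\le C\eta(1+\varrho)\varrho^2 .$$
A dyadic decomposition of (3.2) now yields $|U_G^\eta|\le C(\lambda^{-1}+\eta)$. ∎

**Lemma 8.** *There is $c_0>0$ such that $w_\eta=\bar\Gamma(y_\eta,y_\eta)$ satisfies*
$$|w_\eta|\le C\eta^{5/6},\qquad w_\eta\cdot e_\theta=-(c_0+o(1))\,\eta^{5/3}.$$

*Proof.* Put $\rho=\eta^{-1}\sin\sqrt\eta$, $\ell=\eta^{1/3}$ and $\beta=(1-\tau)^{1/4}$. Note that $\ell/\rho\sim\eta^{5/6}$. We have
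$$w_\eta=-\frac1{2\pi}\int_{-\pi}^\pi\int_0^1\nabla k(X)\,\frac{d\tau}\tau\,d\alpha,\qquad X=\frac{O_\alpha y_\eta-\beta y_\eta}{\tau^{1/4}},$$
where
$$|X|^2=\frac{\eta^{-2}(1-\beta)^2+2\beta\rho^2(1-\cos\alpha)}{\tau^{1/2}},\qquad X\cdot e_\theta=-\frac{\rho\cos\sqrt\eta\,(1-\cos\alpha)}{\tau^{1/4}} .$$
Substitute $\tau=\ell^4u$ and $\alpha=\ell v/\rho$. Then $|X|^2\to(u^2/16+v^2)/\sqrt u$ pointwise. Treating $\beta\ge\frac12$ and $\beta<\frac12$ separately, we also get $|X|^2\ge c(u^2+v^2)/\sqrt u$ on the whole domain of integration.

Both $u^{-1}$ and $u^{-5/4}v^2$ are integrable against $(1+u^{3/4}+|v|u^{-1/4})^{-10}$ on $(0,\infty)\times\mathbb R$. The first fact gives $|w_\eta|\le C\ell/\rho$.

Write $\nabla k(X)=\tilde k(X)X$, with $\tilde k$ radial and Schwartz. The second fact and dominated convergence give
$$\frac{\rho^2}{\ell^2}\,w_\eta\cdot e_\theta\to\frac1{4\pi}\int_0^\infty u^{-1/2}\int_{\mathbb R}x^2\,\tilde k(u^{3/4}/4,x,0)\,dx\,du=-\frac1{4\pi}\int_0^\infty h(u)\,du .$$
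Here we integrated by parts in $x$, and
$$h(u)=u^{-1/2}\int_{\mathbb R}k(u^{3/4}/4,x,0)\,dx=\frac1{4\pi^2}\int_{\mathbb R^2}\cos(u\zeta_1/4)\,e^{-u|\zeta|^4}d\zeta .$$
The first expression shows that $h\in L^1(0,\infty)$. The second shows that
$$\int_0^\infty e^{-\epsilon u}h(u)\,du=\frac1{4\pi^2}\int_{\mathbb R^2}\frac{\epsilon+|\zeta|^4}{(\epsilon+|\zeta|^4)^2+\zeta_1^2/16}\,d\zeta .$$
Letting $\epsilon\downarrow0$ and using Fatou's lemma gives $\int_0^\infty h>0$. ∎

### Proof of Proposition 6

**Step 1: a one-dimensional solution with a quartic minimum in time.** Let
$$f(s)=\int_0^{(1+s)^{-1/4}}(z^4-\tfrac12)^3\,dz .$$
Then $f'(1)=f''(1)=f'''(1)=0<f^{(4)}(1)$, and
$$f(s)-f(1)\ge c\min\{(s-1)^4,1\}\qquad(s\ge0).$$
The function $f$ is a linear combination of $(1+s)^{-j-1/4}$ for $0\le j\le3$. If $\hat G=\zeta^{4j}e^{-\zeta^4}$, then $U_G(0,s)$ is a positive multiple of $(1+s)^{-j-1/4}$. So there is an even solution $P_e$ of $\partial_sU+\partial_\xi^4U=0$, with Schwartz datum, such that $P_e(0,s)=f(s)$.

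The functionals $G\mapsto\partial_\xi^jU_G(0,1)$ are linearly independent on $C_c^\infty$, as their Fourier transforms show. Hence, for either sign, there is an odd solution $P_o$ with $C_c^\infty$ datum such that
$$\partial_\xi^jP_o(0,1)=0\quad(j=1,5,9),\qquad \partial_\xi^3P_o(0,1)=\mp1 .$$
Put $P=P_e+P_o$. Then $|\partial_\xi P(0,s)|\le C\min\{|s-1|^3,1\}$. Since $P$ and $P_{\xi\xi}$ are bounded, Taylor's formula and Young's inequality give
$$P(\xi,s)-f(1)\ge c\min\{(s-1)^4,1\}-C\min\{\xi^2,1\}.$$

To absorb the last term, use the bounded solutions
$$V_n(\xi,s)=\frac{n^2}{\sqrt{2\pi}}\int_{\mathbb R}\big(1-e^{-s\zeta^4/n^4}\cos(\zeta\xi/n)\big)e^{-\zeta^2/2}\,d\zeta ,\qquad n\ge1.$$
They converge to $\xi^2/2$ in $C^\infty_{\rm loc}$. Since $1-e^{-\tau}\cos x\ge\frac12(1-\cos x)$ for $\tau\ge0$,
$$V_n\ge\tfrac{n^2}2\big(1-e^{-\xi^2/2n^2}\big)\ge\tfrac16\min\{\xi^2,1\}.$$
Fix $K>\sup|P_{\xi\xi}|$ so large that, for all $n$,

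$$
P+KV_n-f(1)\ge c\min\{(s-1)^4,1\}+\min\{\xi^2,1\}.
\tag{3.3}
$$

Put $U_\infty=P+K\xi^2/2$.

**Step 2: transfer to three dimensions.** Choose $G_n\in\mathbb R+C_c^\infty$ within uniform distance $1/n$ of $(P+KV_n)(\cdot,0)$. By Lemma 7, we can choose $\eta_n\to0$ so fast that $\eta_n^{1/6}\|G_n\|_\infty\to0$ and

$$
\sup|U_{G_n}^{\eta_n}-P-KV_n|\to0,\qquad U^{\eta_n}_{G_n}\to U_\infty\ \text{ in }C^\infty_{\rm loc},\qquad b^{\eta_n}_{G_n}\cdot e_\theta\to\mp1 .
\tag{3.4}
$$

Let
$$\Xi(U)=(U_s,U_{ss},U_{sss},U_\xi,U_{\xi s},U_{\xi ss})(0,1).$$
Then $\Xi(U_\infty)=0$. On one-dimensional solutions, the components of $\Xi$ are, up to sign, the $\xi$-derivatives of orders $4,8,12,1,5,9$. So there are $E_1,\dots,E_6\in C_c^\infty$ such that the vectors $\Xi(U_{E_j})$ form a basis of $\mathbb R^6$.

By Lemma 7, for large $n$ and $0\le\kappa\le1/n$, there is $G_{n,\kappa}=G_n+\sum_jc_jE_j$ such that $U=U^{\eta_n}_{G_{n,\kappa}}$ satisfies
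$$\Xi(U)=(0,\kappa,0,0,0,0).$$
The coefficients $c_j$ are affine in $\kappa$ and tend to zero uniformly as $n\to\infty$. Thus (3.4) also holds for $G_{n,\kappa}$, uniformly in $\kappa$.

On a small box about $(0,1)$, independent of $n$ and $\kappa$, Taylor's formula gives
$$U-U(0,1)\ge\tfrac\kappa2(s-1)^2+c(s-1)^4-C|s-1|^3|\xi|+c\xi^2\ge\tfrac c2\big((s-1)^4+\xi^2\big).$$
Outside this box, (3.3) and (3.4) give $U-U(0,1)\ge c'>0$ for large $n$.

Hence, for $\kappa>0$, the function $H=U-U(0,1)$ is a ring profile with $y_0=y_{\eta_n}$. Its Hessian in $(\xi,s)$ at the minimum is $\operatorname{diag}(U_{\xi\xi}(0,1),\kappa)$. Consequently, for fixed $n$, we have $A\to\infty$ as $\kappa\downarrow0$.

**Step 3: the sign.** By axisymmetry, $b$ has no azimuthal component. Lemmas 7 and 8 give, uniformly in $\kappa\in[0,1/n]$,
$$b\cdot w=\pm(c_0+o(1))\eta_n^{5/3}+O\big(\eta_n^{11/6}\|G_{n,\kappa}\|_\infty\big)=\pm(c_0+o(1))\eta_n^{5/3}.$$
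Fix $n$ large and let $\kappa\downarrow0$. Then $w$ is fixed, $b$ tends to a vector $b_0$ with $\pm\, b_0\cdot w>0$, and $A\to\infty$. Take $\varepsilon_0$ smaller than $|b_0\cdot w|/(|b_0||w|)$ for both signs. ∎

## 4. Proof of Theorem 3

We may assume $m(+\infty)=1$. Indeed, a constant factor in $m$ is removed by dilating $y$, and $H_g(\lambda\,\cdot)-H_g\in\mathcal H^\infty$ because $y\cdot\nabla H_g=4\Delta^2H_g\in\mathcal H^\infty$.

**Step 1: choice of levels and of the ring profile.** Put
$$\Theta(a)=\int_a^\infty|m'|,\qquad R(a)=\int_a^\infty(m-1),\qquad D(a)=\int_a^\infty(m-1)^2 .$$
We have $|m-1|\le\Theta$. By (M), the non-increasing function $\Theta$ is integrable at $+\infty$, so $s\Theta(s)\to0$.

Since $m$ is not constant, there is $a_0$ with $0<\Theta(a_0)\le\varepsilon_0/40$. On $[a_0,\infty)$, the function $R$ is not identically zero and tends to zero. Let $a_1$ maximize $|R|$ there. Integration by parts gives

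$$
D(a_1)=-R(a_1)R'(a_1)-\int_{a_1}^\infty RR''\le2\Theta(a_1)|R(a_1)|\le\frac{\varepsilon_0}{20}|R(a_1)| .
\tag{4.1}
$$

Choose $a_2>a_1$ with $|R|\le|R(a_1)|/5$ on $[a_2,\infty)$. By Proposition 6, fix a ring profile $H$ with $|b\cdot w|\ge\varepsilon_0|b||w|$ and
$$Q:=-A\,(b\cdot w)\,R(a_1)>5(a_2-a_1).$$
Set $a_3=a_2+2Q$ and $c_*=a_1+3Q/5$. By (4.1),

$$
2A|b||w|D(a)\le Q/10\qquad(a\ge a_1).
\tag{4.2}
$$

We will find two expanders of the form $c_*+\Lambda H+\psi$, with $\psi\in\mathcal H^\infty$ and the same large $\Lambda$. Their values at $y_0$ will lie in $(a_1,a_2)$ and $(a_2,a_3)$ respectively.

**Step 2: the map.** Fix $d_0>0$ with $\Theta(a_1-d_0)\le\frac12$. Fix $\delta_1>0$ so small that (3.1) holds for $\delta\le\delta_1$, with $A_h\le2A$, and that $\{H\le\delta_1\}$ is compact and disjoint from the axis.

For parameters $d\le d_0$, $\delta\le\delta_1$ and $M_0$, put $N=\{H\le\delta\}$ and
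$$\mathcal K=\{\psi\in C(\mathbb R^3)\text{ axisymmetric}:\ |\psi|\le M_0,\ \ |\psi-\psi(y_0)|\le d\text{ on }N\}.$$
For $(a,\psi)\in[a_1,a_3]\times\mathcal K$, define

$$
\Phi=a+\Lambda H+\psi-\psi(y_0),\quad q=m(\Phi)-1,\quad J=(1-q\mathcal T)^{-1}(\Lambda q\nabla\Delta H),\quad \tilde\psi=\mathcal GJ .
\tag{4.3}
$$

We claim that the parameters can be chosen so that, for all such $(a,\psi)$, these definitions make sense and

$$
\tilde\psi\in\mathcal K,\qquad |\tilde\psi(y_0)-A(b\cdot w)R(a)|\le Q/5 .
\tag{4.4}
$$

Below, $o(1)$ refers to $\Lambda\to\infty$ with $d,\delta,M_0$ fixed, uniformly in $(a,\psi)$.

For large $\Lambda$ we have $\Phi\ge\Lambda\delta/2$ off $N$, so $\Lambda\sup_{N^c}|q|=o(1)$. On $N$ we have $|\Phi-a-\Lambda H|\le d$. In particular, $|q|\le\frac12$ everywhere, and $J\in L^2$ is well defined and axisymmetric.

On $N$,
$$|q|\le\Theta(a_1-d_0+\Lambda H),\qquad |q-(m(a+\Lambda H)-1)|\le\int_{-d}^d|m'(a+\Lambda H+s)|\,ds .$$
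Using (3.1) and dominated convergence, we obtain

$$
\Lambda\int_N|q|\le C,\qquad \Big|\Lambda\int_Nq-AR(a)\Big|+\Big|\Lambda\int_Nq^2-AD(a)\Big|\le Cd+o(1),
\tag{4.5}
$$

where $C$ is independent of $d,\delta,M_0,\Lambda$.

Let $B=\sup_N|\nabla\Delta H|$. By Lemma 5(a),
$$\|J\|\le2B\Lambda\|q\|_{L^2(N)}+o(1)=O(\Lambda^{1/2}).$$
Since $J=\Lambda q\nabla\Delta H+q\mathcal TJ$, it follows that

$$
\|J\|_{L^2(N^c)}=o(1),\qquad \|q\mathcal TJ\|_{L^1(N)}\le2B\Lambda\int_Nq^2+o(1).
\tag{4.6}
$$

Thus $\|J\|_{L^1(N)}\le C_1$ for large $\Lambda$, with $C_1$ independent of $d,\delta,M_0$. As $\mathcal G:L^2\to L^\infty$ is bounded,

$$
\tilde\psi(y)=\int_N\bar\Gamma(y,z)\cdot J(z)\,dz+o(1)\qquad\text{uniformly in }y\in\mathbb R^3 .
\tag{4.7}
$$

Take $M_0=1+C_1\sup\{|\bar\Gamma(y,z)|:y\in\mathbb R^3,\ H(z)\le\delta_1\}$. Then $|\tilde\psi|\le M_0$ for large $\Lambda$.

As $\delta\to0$, the set $N$ shrinks to $\mathcal C$ and $B\to|b|$. By Lemma 5(c) and rotational symmetry, uniformly for $y,z\in N$,
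$$\bar\Gamma(y,z)-\bar\Gamma(y_0,z)\to0,\qquad \bar\Gamma(y_0,z)\cdot\nabla\Delta H(z)\to b\cdot w,\qquad |\bar\Gamma(y_0,z)|\to|w| .$$
So (4.5)–(4.7) give, with some $\epsilon(\delta)\to0$ independent of $d$ and $\Lambda$,
$$\sup_N|\tilde\psi-\tilde\psi(y_0)|\le\epsilon(\delta)+o(1),$$
$$|\tilde\psi(y_0)-A(b\cdot w)R(a)|\le2A|b||w|D(a)+Cd+\epsilon(\delta)+o(1).$$
Choose first $d$ small, then $\delta$ small, and then $\Lambda$ large. In view of (4.2), this proves (4.4). All parameters are now fixed.

**Step 3: two fixed points.** Give the closed convex set $\mathcal K$ the topology of locally uniform convergence. The map $(a,\psi)\mapsto\tilde\psi$ has relatively compact range, since its range is bounded in $H^3$.

The map is also continuous. If $(a^{(n)},\psi^{(n)})\to(a,\psi)$, then $q_n\to q$ boundedly and pointwise, and
$$J_n-J=(1-q_n\mathcal T)^{-1}\big[(q_n-q)(\Lambda\nabla\Delta H+\mathcal TJ)\big]\to0\quad\text{in }L^2 .$$

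Put $c(a,\psi)=a-\tilde\psi(y_0)$. By (4.4), for every $\psi\in\mathcal K$,

$$
c(a_1,\psi)\ge a_1+\tfrac45Q>c_*,\qquad c(a_2,\psi)\le a_2+\tfrac25Q<c_*,\qquad c(a_3,\psi)\ge a_3-\tfrac25Q>c_* .
\tag{4.8}
$$

Let $\Pi_i$ be the nearest-point projection of $\mathbb R$ onto $[a_i,a_{i+1}]$. For $i=1,2$, the Schauder–Tychonoff theorem gives a fixed point in $[a_i,a_{i+1}]\times\mathcal K$ of
$$(a,\psi)\mapsto\Big(\Pi_i\big[a+(-1)^{i+1}(c(a,\psi)-c_*)\big],\ \tilde\psi\Big).$$
By (4.8), the first component of the fixed point is not an endpoint. Hence $c(a,\psi)=c_*$ there.

At either fixed point we therefore have
$$\Phi=c_*+\Lambda H+\psi,\qquad J=(m(\Phi)-1)\nabla\Delta\Phi,\qquad \mathcal L\Phi=-\operatorname{div}J .$$
This is the equation in (2.2).

**Step 4: regularity.** Since $\psi\in H^3\subset W^{1,\infty}$, we have $q\in W^{1,\infty}$. Whenever $q\in W^{j,\infty}$, Lemma 5(b) and (2.1) give $J\in\mathcal H^j$. Then $\psi\in\mathcal H^{j+3}\subset W^{j+1,\infty}$, and so $q\in W^{j+1,\infty}$. By induction, $\psi\in\mathcal H^\infty$.

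If $H=H_g$, both fixed points are thus expanders with datum $c_*+\Lambda g$. They are distinct because $\Phi(y_0)=a$. ∎

## 5. Proof of Proposition 4

We show that every expander is the short-time limit of a solution of (1.1), whose initial value depends only on the datum of the expander. No stability or non-degeneracy assumption is needed.

### 5.1. The approximate solution

Assume $0\in\Omega$. Let $\Phi$ be an expander with datum $g$ and with values in a compact subset of $I$. Set $u(x,t)=\Phi(x/t^{1/4})$.

Let $\varphi_*\in C^\infty(\bar\Omega;I)$ satisfy $\partial_\nu\varphi_*=\partial_\nu\Delta\varphi_*=0$. Let $\chi\in C_c^\infty(\Omega;[0,1])$ equal one near $0$. Define

$$
\bar\varphi=\chi u+(1-\chi)\varphi_*,\qquad \varphi_0=\chi g+(1-\chi)\varphi_* .
\tag{5.1}
$$

These $\varphi_0$ form a dense set in the required sense. The functions $\varphi_*$ are dense, by truncation followed by smoothing with the Neumann heat semigroup. Moreover, $\|\varphi_0-\varphi_*\|_{H^1}=O(r^{1/2})$ if $\chi$ is a cutoff at scale $r$.

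The function $\bar\varphi$ takes values in a compact subinterval of $I$. It tends to $\varphi_0$ in $H^1$ as $t\to0$, by dominated convergence for $H_g$ and by scaling for $\Phi-H_g$. For $0<t\le1$, (2.1) and (2.2) give

$$
\begin{gathered}
|\nabla^j\bar\varphi|\le Ct^{-j/4}\quad(j\le4),\qquad \|\bar\varphi\|_{H^2}+\|\nabla\bar\varphi\|_{L^4}^2\le Ct^{-1/8},\\
\|\bar\varphi\|_{H^3}\le Ct^{-3/8},\qquad \|\partial_t\bar\varphi\|\le Ct^{-5/8}.
\end{gathered}
\tag{5.2}
$$

Away from the origin, $H_g(x/t^{1/4})$ is smooth up to $t=0$, and the weight in $\mathcal H^\infty$ gains a factor $t^{1/4}$. So on $\Omega\setminus B_r$, for any fixed $r>0$, both $f=u$ and $f=\bar\varphi$ satisfy

$$
|\nabla^jf|\le Ct^{(1-j)/4}\quad(1\le j\le4),\qquad \|f\|_{H^4(\Omega\setminus B_r)}\le Ct^{-3/8}.
\tag{5.3}
$$

Write
$$\mathcal N(\varphi)=\operatorname{div}(m(\varphi)\nabla\Delta\varphi)=m(\varphi)\Delta^2\varphi+m'(\varphi)\nabla\varphi\cdot\nabla\Delta\varphi .$$
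The residual $\mathcal E=\partial_t\bar\varphi+\mathcal N(\bar\varphi)=\mathcal N(\bar\varphi)-\chi\mathcal N(u)$ vanishes near $0$. By (5.3),

$$
\|\mathcal E(t)\|\le Ct^{-3/8}.
\tag{5.4}
$$

Let $\mathcal A=\mathcal N'(\bar\varphi)$, where

$$
\mathcal N'(\varphi)v=m\Delta^2v+m'\nabla\varphi\cdot\nabla\Delta v+m'\nabla\Delta\varphi\cdot\nabla v+(m'\Delta^2\varphi+m''\nabla\varphi\cdot\nabla\Delta\varphi)v
\tag{5.5}
$$

and $m,m',m''$ are evaluated at $\varphi$.

### 5.2. The linearized equation

Let $0<\gamma<1/8$ and $T\le1$. Put $[v]=t^{-1}\|v\|+\|v\|_{H^4}$. Define Hilbert spaces $Y$ and $X$ by
$$\|f\|_Y^2=\int_0^Tt^{-2\gamma}\|f\|^2dt,\qquad \|v\|_X^2=\int_0^Tt^{-2\gamma}\big(\|\partial_tv\|^2+[v]^2\big)dt,$$
with $\partial_\nu v=\partial_\nu\Delta v=0$ for $v\in X$. We use the same norms on $\mathbb R^3$. All constants below are independent of $T$.

Interpolation gives

$$
\|\nabla^jv\|\le Ct^{1-j/4}[v]\quad(j\le4),\qquad \|\nabla^3v\|_{L^6}\le C[v].
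\tag{5.6}
$$

Integrate the identities $\frac d{dt}\|v\|^2=2(\partial_tv,v)$ and $\frac d{dt}\|\Delta v\|^2=2(\partial_tv,\Delta^2v)$ from $t'$ to $t$, and average over $t'\in(t/2,t)$. This gives the first of the following bounds. The second then follows from the Gagliardo–Nirenberg inequality:

$$
t^{-1/2}\|v\|+\|v\|_{H^2}\le Ct^\gamma\|v\|_X,\qquad e(v):=\|v\|_{L^\infty}+\|\nabla v\|_{L^3}\le Ct^{\gamma+1/8}\|v\|_X .
\tag{5.7}
$$

**Lemma 9.** *For all but finitely many $\gamma\in(0,1/8)$, and for all small $T$, the operator $\partial_t+\mathcal A:X\to Y$ has a linear right inverse $S$ bounded independently of $T$.*

*Proof.* **Step 1: the whole space.** Let $\mathcal A_*=\mathcal N'(u)$ on $\mathbb R^3$. On compact time intervals in $(0,\infty)$, the operator $\partial_t+\mathcal A_*$ is uniformly parabolic, and its coefficients have bounded derivatives of all orders. Its Cauchy problem is therefore well posed in $L^2$. We have
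$$(\mathcal A_*v,v)=\int m(u)|\Delta v|^2+\int\Delta v\,\nabla(m(u))\cdot\nabla v+\frac12\int\operatorname{div}(m'(u)\nabla\Delta u)\,v^2 .$$
The coefficients in the last two integrals tend to zero at infinity, uniformly for $t\in[1,16]$. So for each $\epsilon>0$ there is a ball $B$ with
$$(\mathcal A_*v,v)\ge c\|\Delta v\|^2-\epsilon\|v\|^2-C\|v\|_{L^2(B)}^2 .$$

Let $v$ solve the homogeneous equation with $v(1)=z$, and put $(Mz)(x)=v(2x,16)$. The dilation contributes a factor $1/8$ to the squared norm. For small $\epsilon$, Gronwall's inequality therefore gives
$$\|Mz\|^2\le\tfrac14\|z\|^2+C\int_1^{16}\|v\|^2_{L^2(B)}dt .$$
The map $z\mapsto v|_{B\times(1,16)}$ is compact into $L^2$, by the Aubin–Lions lemma. Thus $M$ has essential norm at most $\frac12$, and it has only finitely many spectral points of modulus at least one. Excluding finitely many $\gamma$, we may assume that its spectrum misses the circle of radius $\varrho=16^{\gamma+1/8}$.

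Given $f\in Y(\mathbb R^3)$, extend it by zero for $t>T$. For $n\in\mathbb Z$ and $t\in[1,16]$, put
$$f_n(x,t)=16^nf(2^nx,16^nt),\qquad v_n(x,t)=v(2^nx,16^nt),\qquad z_n=v_n(\cdot,1).$$
Then $\|f\|_Y^2$ is comparable to $\sum_n\varrho^{-2n}\|f_n\|_{L^2L^2}^2$. By scale invariance, solving $(\partial_t+\mathcal A_*)v=f$ amounts to solving $(\partial_t+\mathcal A_*)v_n=f_n$ with the matching conditions
$$z_{n+1}=Mz_n+h_n .$$
Here $h_n$ is the rescaled Duhamel term, and $\|h_n\|\le C\|f_n\|_{L^2L^2}$.

The operators $\varrho e^{i\vartheta}-M$, $\vartheta\in\mathbb R$, are uniformly invertible. By Fourier series in $n$, the recurrence has a unique solution with $(\varrho^{-n}z_n)\in\ell^2(\mathbb Z;L^2)$, and
$$\sum_n\varrho^{-2n}\|z_n\|^2\le C\|f\|_Y^2.$$
Parabolic regularity on two consecutive time intervals gives
$$\|v_n\|_{L^2H^4\cap H^1L^2}\le C\big(\|z_{n-1}\|+\|f_{n-1}\|_{L^2L^2}+\|f_n\|_{L^2L^2}\big).$$
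Summing the squares with weights $\varrho^{-2n}$ gives $\|v\|_X\le C\|f\|_Y$. Call this right inverse $S_1$.

**Step 2: the principal part in $\Omega$.** For $v\in X$ we have $\int_0^Tt^{-2\gamma-1}\|\Delta v\|^2dt<\infty$. Hence $t^{-2\gamma}\|\Delta v\|^2\to0$ along a sequence $t\to0$, and integration by parts in time gives $(\partial_tv,\Delta^2v)_Y\ge0$.

Let $\mathfrak m(x,t)$ be measurable and lie between two fixed positive constants. Testing with $\Delta^2v$, and using elliptic regularity and Hardy's inequality $\|v/t\|_Y\le C\|\partial_tv\|_Y$, gives
$$\|v\|_X\le C\|\partial_tv+\mathfrak m\Delta^2v\|_Y .$$
For constant $\mathfrak m$, the range contains every $f$ vanishing near $t=0$, by the spectral theorem. So the operator is onto. By the method of continuity, $\partial_t+m(\bar\varphi)\Delta^2$ has a bounded inverse $S_2$.

**Step 3: gluing.** Choose cutoffs $\zeta,\chi_1,1-\chi_2\in C_c^\infty(\Omega)$, all equal to one near $0$, such that
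$$\chi_1=1\text{ on }\operatorname{supp}\zeta,\qquad \chi_2=1\text{ on }\operatorname{supp}(1-\zeta),\qquad \chi=1\text{ near }\operatorname{supp}\chi_1 .$$
Put $v_1=S_1(\zeta f)$, $v_2=S_2((1-\zeta)f)$ and $S_0f=\chi_1v_1+\chi_2v_2$.

Then $(\partial_t+\mathcal A)S_0f-f$ is a sum of terms containing $\nabla^jv_i$ with $j\le3$. Their coefficients vanish near $0$, and are $O(t^{(j-3)/4})$ by (5.3) and (5.5). By (5.6), this error has $Y$-norm at most $CT^{1/4}\|f\|_Y$. A Neumann series completes the proof. ∎

### 5.3. The nonlinear problem

Fix an admissible $\gamma$. Let $v$ lie in the closed unit ball of $X$, and set $\varphi=\bar\varphi+v$. For small $T$, (5.7) keeps $\varphi$ in a fixed compact subinterval of $I$.

Put $\mu=-\Delta\varphi+F'(\varphi)$. Let $\sigma$ solve the linear Neumann problem
$$\partial_t\sigma-\Delta\sigma+p(\varphi)\sigma=p(\varphi)\mu,\qquad\sigma(0)=\sigma_0.$$
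Choose $W$ with $W'=mF''$, and define
$$\mathcal Q(v)=\mathcal N(\bar\varphi+v)-\mathcal N(\bar\varphi)-\mathcal Av,\qquad \mathcal B(v)=\Delta W(\varphi)+p(\varphi)(\sigma-\mu).$$
A fixed point of

$$
v\mapsto S\big(\mathcal B(v)-\mathcal Q(v)-\mathcal E\big)
\tag{5.8}
$$

solves (1.1), including the boundary and initial conditions.

By (5.2) and (5.5), the quantity $|(\mathcal N'(\bar\varphi+v)-\mathcal A)z|$ is at most a constant times
$$
\begin{aligned}
&|v||\nabla^4z|+(t^{-1/4}|v|+|\nabla v|)|\nabla^3z|+(t^{-3/4}|v|+|\nabla^3v|)|\nabla z|\\
&\quad+\big(t^{-1}|v|+t^{-3/4}|\nabla v|+t^{-1/4}|\nabla^3v|+|\nabla v||\nabla^3v|+|\nabla^4v|\big)|z| .
\end{aligned}
$$
For small $T$ we have $e(v)\le1$. By (5.6) and Hölder's inequality, the $L^2$ norm of this expression is then at most $C(e(v)[z]+e(z)[v])$. Thus $\mathcal Q(0)=0$ and, on the unit ball,
$$\|\mathcal Q(v_1)-\mathcal Q(v_2)\|_Y\le CT^{\gamma+1/8}\|v_1-v_2\|_X .$$

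Next, (5.2) and (5.7) give
$$\|\mu\|+\|\Delta W(\varphi)\|\le Ct^{-1/8},$$
$$\|\mu_1-\mu_2\|+\|\Delta W(\varphi_1)-\Delta W(\varphi_2)\|\le Ct^{-1/8}\|v_1-v_2\|_X .$$
The $L^2$ estimate for the nutrient equation gives $\sup_t\|\sigma\|\le C$ and $\sup_t\|\sigma_1-\sigma_2\|\le C\|v_1-v_2\|_X$. Hence the size and the Lipschitz constant of $\mathcal B$, as a map from the unit ball into $Y$, are $O(T^{3/8-\gamma})$.

Finally, $\|\mathcal E\|_Y\le CT^{1/8-\gamma}$ by (5.4). So for small $T$, the map (5.8) is a contraction of the unit ball.

Its fixed point gives a solution with the required regularity, by (5.2), (5.7) and the equations. On $[\tau,T]$ with $\tau>0$, testing the three equations with $\mu$, $\partial_t\varphi$ and $\sigma$ gives (1.2). The identity extends to $\tau=0$, because $\varphi$ is bounded and $(\varphi,\sigma)\in C([0,T];H^1\times L^2)$.

The correction satisfies $\partial_tv\in L^2L^2$ and $v\in L^\infty H^2\cap L^4H^3$. Together with (5.2), this proves the weak Lebesgue version of (1.3).

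Now apply the construction to two distinct expanders $\Phi_1,\Phi_2$ with the same datum, using the same $\chi$, $\varphi_*$ and $\sigma_0$. By (5.1), the two solutions have the same initial data. By (5.7),
$$\lim_{t\downarrow0}\|\varphi_1(t)-\varphi_2(t)\|_{L^\infty(\Omega)}=\|\Phi_1-\Phi_2\|_{L^\infty(\mathbb R^3)}>0 .$$
This proves Proposition 4. ∎

## 6. Proofs of Theorems 1 and 2

Theorem 1 follows from Theorem 3 and Proposition 4, since expanders are bounded.

If $\Phi_1,\Phi_2$ are expanders for $m$ with the same datum, then $s_0+\delta\Phi_1$ and $s_0+\delta\Phi_2$ are expanders for $m((\cdot-s_0)/\delta)$ with the same datum. Their ranges shrink to $\{s_0\}$ as $\delta\to0$. Taking $s_0=0$ and applying Proposition 4 proves Theorem 2(a).

For (b), pick $s_0$ in the prescribed subinterval, and let $0<\epsilon<m_0(s_0)$. The mobility $m_0(s_0)+\epsilon\tanh s$ satisfies (M). Take a cutoff $0\le\zeta\le1$, equal to one near $s_0$ and supported in the part of the subinterval where $|m_0-m_0(s_0)|<\epsilon$. Set
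$$m(s)=\zeta(s)\Big(m_0(s_0)+\epsilon\tanh\frac{s-s_0}\delta\Big)+(1-\zeta(s))\,m_0(s).$$
Then $m>0$ and $|m-m_0|\le2\epsilon$. For small $\delta$, the two rescaled expanders take values where $\zeta=1$, so they are expanders for $m$. Proposition 4 applies. ∎
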